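\documentclass[a4paper,11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BC}{\mathbb C}\newcommand{\BF}{\mathbb F}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BT}{\mathbb T}\newcommand{\BZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}
\newcommand{\fA}{\mathfrak A}\newcommand{\fB}{\mathfrak B}\newcommand{\fE}{\mathfrak E}
\newcommand{\fL}{\mathfrak L}\newcommand{\fp}{\mathfrak p}
\newcommand{\ma}{\mathsf a}\newcommand{\mb}{\mathsf b}
\newcommand{\mc}{\mathsf c}\newcommand{\md}{\mathsf d}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Frob}{Frob}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

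\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Goldfeld's conjecture for quadratic twists by products of inert primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\BQ$ be an elliptic curve with no rational point of order $2$. Zhai proved a non-vanishing theorem for the twists of $E$ by products of primes inert in its cubic $2$-division field, assuming that the algebraic part of $L(E,1)$ has the least possible $2$-adic valuation. With no assumption on $L(E,1)$, we prove that $100\%$ of these twists have analytic rank $0$ or $1$. The inert primes may be replaced by any subset of positive density. The result extends to newforms of weight $2$, and its rank zero part to newforms of every even weight.
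\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E/\BQ$ be an elliptic curve of conductor $N$ and discriminant $\Delta_E$, with $E[2](\BQ)=0$, and let $F$ be the cubic field generated by a point of order $2$. For a square-free integer $M$, we denote by $E^{(M)}$ the corresponding quadratic twist, and by $L^{(alg)}(E^{(M)},1)\in\BQ$ its central $L$-value divided by its least positive real N\'eron period. We put $\ord_2(0)=\infty$. If $P$ is a set of odd primes, let
$$
\cM(P)=\{M=\pm q_1\cdots q_r:\ M\equiv1 \bmod 4,\ \text{the $q_i\in P$ distinct}\}.
$$
The density and upper density of a subset of $\cM(P)$ are always taken relative to $\cM(P)$, ordered by $|M|$.

Take for $P$ the odd primes of good reduction which are inert in $F$. The main theorem of Zhai \cite[Theorem 1.1]{Zhai} says that $L^{(alg)}(E^{(M)},1)$ is a $2$-adic unit for all $M\in\cM(P)$, provided that $E$ is optimal with odd Manin constant, $\Delta_E<0$, and $L^{(alg)}(E,1)$ is itself a $2$-adic unit. There is a companion result for $\Delta_E>0$ \cite[Theorem 1.3]{Zhai}. We prove the following theorem, which has none of these hypotheses and covers both root numbers.

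\begin{thm}\label{thmE}
Let $E/\BQ$ be any elliptic curve with $E[2](\BQ)=0$. Let $P$ be any set of odd primes of good reduction, inert in $F$, which has positive natural density.
\begin{enumerate}
\item For all $M\in\cM(P)$ outside a set of density zero, the order of vanishing of $L(E^{(M)},s)$ at $s=1$ is $0$ if the root number is $+1$, and $1$ if the root number is $-1$.
\item For each $\delta>0$ there is a constant $c$ such that the $M\in\cM(P)$ with root number $+1$ and $\ord_2(L^{(alg)}(E^{(M)},1))>c$ have upper density at most $\delta$.
\end{enumerate}
Hence, for $100\%$ of $M\in\cM(P)$, the rank of $E^{(M)}(\BQ)$ equals the analytic rank, and the Tate--Shafarevich group of $E^{(M)}$ is finite.
\end{thm}

\begin{cor}\label{corE}
Let $P$ consist of all odd primes of good reduction which are inert in $F$. If $\BQ(\sqrt{-N})\neq\BQ(\sqrt{\Delta_E})$, then analytic ranks $0$ and $1$ each occur with density $\frac12$ in $\cM(P)$. Otherwise all the twists have the same root number as $E$, and the corresponding rank occurs with density $1$.
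\end{cor}

For example, the curve
$$
389A1:\ y^2+y=x^3+x^2-2x
$$
has discriminant $389$, and its odd inert primes are $5,7,13,19,\ldots$. Half of its twists in $\cM(P)$ have analytic rank $0$, and half have analytic rank $1$. The curve itself has rank $2$, so the exceptional set in Theorem \ref{thmE} need not be empty.

\medskip

Theorem \ref{thmE} is a special case of two results on modular forms. Let $f=\sum a_ne(nz)$ be a normalised newform of weight $2k\geq2$ for $\Gamma_0(N)$, with arbitrary coefficient field. Fix an isomorphism $\BC\cong\overline\BQ_2$, so that $\ord_2$ is defined on $\BC$, and put
$$
S=\{q\nmid 2N \text{ prime}:\ \ord_2(a_q)=0\}.
$$
By the Chebotarev theorem, $S$ has positive density as soon as it is non-empty. For the newform of $E$, it is the set in Corollary \ref{corE}. Write $f^{(M)}$ for the twist of $f$ by the character of $\BQ(\sqrt M)$.

\begin{thm}\label{thm0}
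Let $P\subset S$ have positive natural density. For each $\delta>0$ there is a constant $c$ such that the $M\in\cM(P)$ for which $f^{(M)}$ has root number $+1$ and $\ord_2(L(f^{(M)},k))>c$ have upper density at most $\delta$. In particular, the $M\in\cM(P)$ with root number $+1$ and $L(f^{(M)},k)=0$ have density zero.
\end{thm}

Since $\sqrt M$ is a $2$-adic unit, it makes no difference here whether we use the $L$-value or its algebraic part.

\begin{thm}\label{thm1}
Assume that $f$ has weight $2$, and let $P\subset S$ have positive natural density. Then the $M\in\cM(P)$ for which $f^{(M)}$ has root number $-1$ and $L'(f^{(M)},1)=0$ have density zero.
\end{thm}

Both theorems apply to the newform of weight $2$ and level $23$, for which $a_3^2=5$. The first also applies to the rational newform of weight $4$ and level $13$, for which $a_3=-7$.

\medskip

We now compare these statements with earlier work. Zhai's calculation of exact valuations was extended in \cite{CLZ,Zhai2,ANS}, under hypotheses on the initial $L$-value. Kriz and Li \cite{KL} proved a rank one analogue, under a hypothesis on the $2$-adic logarithm of a Heegner point. Ono \cite{Ono} and Kriz--Nordentoft \cite{KN} propagate a suitably chosen non-vanishing twist, and obtain lower bounds of the shape $X/(\log X)^{1-\alpha}$ for the number of non-vanishing twists.

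For elliptic curves, OpenAI \cite{OA1} has recently announced the $2$-converse theorem, which with Smith's work \cite{Smith} gives Goldfeld's conjecture for the family of all square-free twists. See also Burungale--Tian \cite{BT}, and \cite{OA2} for the $2$-part of the Birch and Swinnerton-Dyer formula. The set $\cM(P)$ has density zero among the integers, so that density theorem gives no information about it. Moreover, by \cite[Lemma 2.10]{MR}, the $2$-Selmer group of $E^{(M)}$ for $M\in\cM(P)$ depends only on the square classes of $M$ at the places dividing $2N\infty$. Thus $2$-descent and the $2$-converse settle the classes where this group has dimension at most one, whereas Theorem \ref{thmE} allows any dimension. Our proofs use neither a converse theorem nor Selmer group statistics.

The proof has two halves. In Section 2 we show that an element of the $2$-adic group ring of $\BF_2^n$ which is very small at a positive proportion of the characters is small on a whole coset of bounded codimension. In Sections 3--5 we show that central values are small on no such coset. For this we reduce a family of Shintani lifts modulo $2$, and use the inertia groups at the twisting primes to produce many units in its Hecke algebra. Section 6 treats root number $-1$.

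Several ideas are borrowed. Group ring congruences between twists underlie \cite{Zhai,KN,OA1,BT}. Passing from half-integral to integral weight modulo $2$, and then substituting primes by the Chebotarev theorem, is the method of Ono--Skinner \cite{OS}. Trace identities for the resulting forms are exploited in \cite{OA1}. Reducing Heegner points at an inert prime goes back to the Jochnowitz congruences of \cite{BD}, and ternary theta series of finite $2$-adic precision are obtained in this way in \cite{OA1}. Section 4 uses the pseudo-representations of \cite{Wiles} and the local analysis at auxiliary primes of \cite{TW}. Section 2 uses decoupling in the spirit of \cite{CTV}, and the cubes of Section 5 resemble the grids in Smith's work.

We obtain no rate of convergence, and we do not determine the distribution of the valuations. We also do not treat twists with many prime factors outside $S$, or root number $-1$ in weight greater than $2$.

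\section{Zeros of elements of a group ring}

Let $V$ be a finite $\BF_2$-vector space. Let $\Lambda(V)$ be the ring of functions $V\to\BZ_2$ spanned by the characters $(-1)^l$, with $l$ a linear form. It is stable under translation, so it is also defined for affine spaces, and it is preserved by affine pull-back. Choose a basis $e_1,\ldots,e_n$ with coordinates $v_i\in\{0,1\}$, and put
$$
x_i=1-(-1)^{v_i}=2v_i,\qquad x_I=\prod_{i\in I}x_i .
$$
Then $x_i^2=2x_i$, and the $x_I$ form a $\BZ_2$-basis of $\Lambda(V)$. In particular $2^n\Psi\in\Lambda(V)$ for every $\Psi:V\to\BZ_2$. If $\Phi=\sum c_Ix_I$, then $2^{|I|}c_I$ is a signed sum of values of $\Phi$. The aim of this section is the following result.

\begin{thm}\label{zeros}
For all $\delta>0$ and $K\geq0$ there are integers $C$ and $K_1$ with the following property. For every $V$ and every $Z\subset V$ of density at least $\delta$, there is an affine subspace of codimension at most $C$ on which $\ord_2\Phi\geq K$ for all $\Phi\in\Lambda(V)$ satisfying $\ord_2\Phi\geq K_1$ on $Z$.
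\end{thm}

For $j\geq0$ define a symmetric multilinear form $D_j\Phi:V^j\to\BF_2$, linear in $\Phi$, by
$$
D_j\big((-1)^l\big)(u_1,\ldots,u_j)=l(u_1)\cdots l(u_j).
$$
It commutes with restriction to subspaces, and is unchanged when $\Phi$ is translated. We have $c_I\equiv D_{|I|}\Phi((e_i)_{i\in I})\bmod 2$, and
\begin{equation}\label{diag}
D_j\Phi(u,u,u_3,\ldots,u_j)=D_{j-1}\Phi(u,u_3,\ldots,u_j).
\end{equation}
Let $J(Z)$ be the ideal of functions in $\Lambda(V)$ vanishing on $Z$. Then $\Lambda(V)/J(Z)$ is free of rank $|Z|$. For a subspace $W$ we have
\begin{equation}\label{semi}
\dim_{\BF_2}\Lambda(W)/(2,J(Z)|_W)\geq |W|\,|Z|/|V|.
\end{equation}
Indeed, if $W$ is spanned by $e_1,\ldots,e_r$, this is Nakayama's lemma for $\Lambda(V)/(2,J(Z))$ as a module over $\BF_2[x_{r+1},\ldots,x_n]/(x_i^2)$.

The first lemma is an elementary relative of the restriction theorems for tensors in \cite{Karam}.

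\begin{lem}\label{witness}
For all $d\geq1$ and $c\geq0$ there are $n$ and $c'$ as follows. Let $\Omega$ be a set of symmetric $d$-linear forms on $V$, and suppose that there is no subspace of codimension at most $c'$ on which they all vanish. Then there is a subspace $V_1$ of dimension at most $n$, having no subspace of codimension at most $c$ on which they all vanish.
\end{lem}

\begin{proof}
Put $r=d2^{cd}+1$, $n=rd$ and $c'=rn^{d-1}$. For $i=1,\ldots,r$ choose successively $\omega_i\in\Omega$ and vectors $u_{i1},\ldots,u_{id}$ with $\omega_i(u_{i1},\ldots,u_{id})=1$. We require these vectors to be killed by all the linear forms $\omega_h(z_1,\ldots,z_{d-1},\cdot)$, where $h<i$ and the $z$'s are vectors chosen at earlier steps. This imposes at most $c'$ conditions. Let $V_1$ be the span of all the $u_{i\nu}$.

If $H\subset V_1$ has codimension at most $c$, there are $i_0<\cdots<i_d$ such that $u_{i_s\nu}\equiv u_{i_0\nu}\bmod H$ for all $s,\nu$. Expand $\omega_{i_0}(u_{i_01}+u_{i_11},\ldots,u_{i_0d}+u_{i_dd})$. In each term except the first, exactly one argument comes from the latest step that occurs, so that term vanishes. The sum is therefore $1$.
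\end{proof}

\begin{lem}\label{diagonal}
For all $d\geq2$ and $\delta>0$ there is an $s$ as follows. Let $\Phi\in\Lambda(V)$ satisfy $D_0\Phi=D_1\Phi=0$. Suppose that on some subspace $W$ of dimension $ds$ we have
$$
\Phi\equiv m_1+\cdots+m_s+(\text{monomials of degree}>d)\mod 2\Lambda(W),
$$
where the $m_i$ are monomials of degree $d$ in disjoint sets of variables. Then the zero set $Z$ of $\Phi$ has density less than $\delta$.
\end{lem}

\begin{proof}
Write $\Phi=2\Psi+\sum_{I\in\mathcal I}x_I$, with all $|I|\geq2$. We have $(2\Psi)^i/i!\in2\Lambda(V)$ for $i\geq1$, and $x_I^i/i!=2^{|I|(i-1)}x_I/i!\in2\Lambda(V)$ for $i\geq2$. Hence $\exp(X\Phi)$ has coefficients in $\Lambda(V)$, and is congruent to $\prod_{I\in\mathcal I}(1+x_IX)$ modulo $2$. Its non-constant coefficients lie in $J(Z)$.

Restrict to $W$ and take terms of lowest degree. In the graded ring associated with the local ring in \eqref{semi}, we obtain $\prod_{i}(1+m_iX)=1$. As $(1+m_iX)^2=1$, it follows that for each $I\subset\{1,\ldots,s\}$,
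\begin{equation}\label{straight}
\prod_{i\in I}m_i=\sum_{\substack{I'\cap I=\emptyset\\|I'|=|I|}}\ \prod_{i\in I'}m_i .
\end{equation}
Given a square-free monomial, call $i$ \emph{full} if $m_i$ divides it, and \emph{empty} if it involves no variable of $m_i$. Suppose that some initial segment $\{1,\ldots,t\}$ has more full than empty indices. Apply \eqref{straight} to the set $I$ of full indices in this segment. In each surviving term $I'$ consists of empty indices, and so contains an index greater than $t$. Thus $\sum_{i\text{ full}}2^i$ increases.

Consequently the graded ring is spanned by the monomials having no such segment. Their proportion is the probability that a random walk with steps $1,-1,0$, of probabilities $2^{-d},2^{-d},1-2^{1-d}$, stays non-positive for $s$ steps. This tends to $0$ as $s\to\infty$, and we conclude by \eqref{semi}.
\end{proof}

\begin{prop}\label{exact}
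For all $d\geq0$ and $\delta>0$ there is a constant $C(d,\delta)$ as follows. If $Z\subset V$ has density at least $\delta$, there is a subspace of codimension at most $C(d,\delta)$ on which $D_j\Phi=0$ for all $j\leq d$ and all $\Phi\in J(Z)$.
\end{prop}

\begin{proof}
The case $d=0$ holds because every $\Phi$ is constant modulo $2$. If the forms $D_1\Phi$, for $\Phi\in J(Z)$, span a space of dimension $t$, then the algebra $\Lambda(V)/(2,J(Z))$ is generated by $\dim V-t$ elements of square zero. So $2^{-t}\geq\delta$, which settles $d=1$.

Let $d\geq2$ and argue by induction. The word ``bounded'' will mean bounded in terms of $d$ and $\delta$. Replace $V$ by a coset, on which $Z$ has density at least $\delta$, of the subspace given for $d-1$. Let $J$ be the module of restrictions to it of the original functions. Then $D_j\Phi=0$ for $j<d$ and $\Phi\in J$, so by \eqref{diag} the vector space $\Omega=\{D_d\Phi:\Phi\in J\}$ consists of alternating forms. Put $c=C(d-1,\delta/2)$, and take $c'$ from Lemma \ref{witness}.

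Let $U\subset V$ have bounded codimension. If $\Omega$ vanishes on a subspace of $U$ of codimension at most $c'$, we are done. Otherwise, we claim that there are subspaces $W,U'\subset U$, with $\dim W=d$, $W\cap U'=0$ and $U'$ of bounded codimension, such that $\Omega|_W\neq0$ and
\begin{equation}\label{mixed}
\omega(W^{d-j}\times U'^j)=0\qquad(\omega\in\Omega,\ 0<j<d).
\end{equation}
Take $V_1\subset U$ from Lemma \ref{witness}. For at least a proportion $\delta/2$ of the $v\in V$, the set $(Z+v)\cap V_1$ has density at least $\delta/2$ in $V_1$. So there are $Z_1\subset V_1$ of density at least $\delta/2$, and $Z_2\subset V$ of density at least $\delta2^{-|V_1|-1}$, with $Z_1+Z_2\subset Z$. Let $H_1\subset V_1$ and $H_2\subset V$ be the subspaces given for $Z_1,Z_2$ by the case $d-1$.

Extend a basis of $J(Z_1)$ to a basis $(\alpha_i)$ of $\Lambda(V_1)$. For $\Phi\in J$ write $\Phi(u+v)=\sum\alpha_i(u)\beta_i(v)$, with $\beta_i\in\Lambda(V)$. For each $i$, either $\alpha_i\in J(Z_1)$ or $\beta_i\in J(Z_2)$. Hence
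$$
D_d\Phi(u_1,\ldots,u_{d-j},v_1,\ldots,v_j)=\sum_iD_{d-j}\alpha_i(u_1,\ldots,u_{d-j})\,D_j\beta_i(v_1,\ldots,v_j)
$$
vanishes on $H_1^{d-j}\times H_2^j$ for $0<j<d$. Since $H_1$ has codimension at most $c$ in $V_1$, we have $\Omega|_{H_1}\ne0$. We can therefore choose $W\subset H_1$ and $U'\subset U\cap H_2$ as claimed.

Start from $U=V$ and repeat with $U'$ in place of $U$. It suffices to show that this cannot be done $2s$ times, with $s$ as in Lemma \ref{diagonal}. Otherwise we obtain independent subspaces $W_1,\ldots,W_{2s}$, between which all mixed terms vanish by \eqref{mixed}. By averaging over $\Omega$, some $D_d\Phi$ is non-zero on at least $s$ of them. On the sum of these $s$ subspaces, $\Phi$ has the shape in Lemma \ref{diagonal}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zeros}]
We first show that Proposition \ref{exact} remains true, with a larger constant, for all $\Phi$ whose valuation on $Z$ is large enough in terms of $d$ and $\delta$. Fix $1\leq j\leq d$, and take $n,c'$ from Lemma \ref{witness} for $j$-linear forms and $c=C(d,\delta)$. Consider the forms $D_j\Phi$ with $\ord_2\Phi>n$ on $Z$. If they vanish on no common subspace of codimension at most $c'$, take $V_1$ as in the lemma, and a coset of $V_1$ on which $Z$ has density at least $\delta$. On this coset $\Phi\cdot1_Z$ lies in $2\Lambda$. So $\Phi-\Phi\cdot1_Z$ lies in $\Lambda$, vanishes on $Z$, and has the same $D_j$ as $\Phi$. This contradicts Proposition \ref{exact}.

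Now use induction on the integer $K$, the case $K=0$ being trivial. Suppose that $C$ and $K_1\geq K$ work for $K$. Apply the previous paragraph with $d=K_1$, and choose a coset of the resulting subspace on which $Z$ has density at least $\delta$. On this coset, each $\Phi$ of large enough valuation on $Z$ can be written as $2\Phi'+\Phi''$, with $\Phi'\in\Lambda$ and $\Phi''$ a combination of monomials of degree greater than $K_1$. Then $\ord_2\Phi''>K_1$ everywhere, and $\ord_2\Phi'\geq K_1$ on $Z$. The induction hypothesis, applied to the functions $\Phi'$, gives the result for $K+1$.
\end{proof}

\section{Cycle integrals}

From now on $f$ is as in the introduction and $S\neq\emptyset$. Let $\bar\rho$ be the semisimple residual representation of $\Gamma=\Gal(\overline\BQ/\BQ)$ attached to $f$, and $F_0$ the field which it cuts out. Let $\cO_0$ be the ring of integers of a sufficiently large finite extension of $\BQ_2$, depending only on $f$, and $\BF$ its residue field. In particular $\cO_0$ contains the $a_n$ and the values of all characters modulo $2N$, and $\BF$ contains the eigenvalues of $\bar\rho$. We write $\omega(n)$ for the number of prime factors of $n$.

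We index twists by the positive integers $n=|M|$, and put $\chi_n=\leg{\cdot}{n}$ and $L_n(s)=L(f^{(M)},s)$. Let $N^*$ be either $2N$, or $2N\ell$ for a prime $\ell\nmid2N$ outside $S$. A \emph{class for $N^*$} is the set of positive square-free integers prime to $N^*$ with a given image in $\prod_{p\mid N^*}\BZ_p^\times/\BZ_p^{\times2}$. If $\epsilon_p$, for $p\mid N$, are the Atkin--Lehner eigenvalues of $f$, the root number of $L_n$ is
\begin{equation}\label{sign}
(-1)^k\chi_n(-N)\prod_{p\mid N}\epsilon_p .
\end{equation}
It is constant on a class, and we call it the sign of the class. By \cite[Theorem B]{FH}, a class of sign $+1$ (resp. $-1$) contains infinitely many $n$, prime to any given integer, with $L_n(k)\neq0$ (resp. $L_n'(k)\neq0$).

The expression of $L_n(k)$ by modular symbols \cite{Manin} shows that its valuations form a discrete set which is bounded below. In each class for $2N$ of sign $+1$, fix an element $a_{\min}$ at which $\ord_2L_n(k)$ is least, and for $a$ in that class put
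$$
w'(a)=\tfrac12\ord_2\big(L_a(k)/L_{a_{\min}}(k)\big)\geq0 .
$$
The following definition lets us treat the two signs together.

\begin{defn}\label{system}
Let $\cD',\cD$ be classes for $N^*$, with $\cD'$ of sign $+1$. Let $B$ be a positive integer or $\infty$, and let $w:\cD\to\BQ\cup\{\infty\}$ attain a finite minimum $w_0\leq B-1$. For square-free $m>1$ prime to $N^*$, the set $V_m=\{a\in\cD':a\mid m\}$ is empty or an affine subspace of $\BF_2^{\omega(m)}$. A \emph{system of precision $B$} for $w$ is a collection of series
$$
g_m=\sum_{n\geq1}c_m(n)e(nz),\qquad c_m(n)\in\cO_0\otimes\Lambda(V_m),
$$
with the following properties.
\begin{enumerate}
\item[(S1)] $c_m(n)=0$ unless $n$ is prime to $mN^*$ and, at each $p\mid N^*$, $mn$ lies in the square class of the products $ab$ with $a\in\cD'$, $b\in\cD$.
\item[(S2)] If $mn$ is square-free and $mn=ab$ with $a\in V_m$, $b\in\cD$, then
$$\min\big(B,\ord_2c_m(n)(a)\big)=\min\big(B,w'(a)+w(b)\big).$$
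\item[(S3)] For $a\in V_m$, the series $g_m(a)$ is a modular form of weight $k+\frac12$, level dividing a power of $mN^*$, and character $\chi_a\xi_m$. Here $\xi_m$ is independent of $a$, has $2$-power order, and takes values in $\cO_0$.
\item[(S4)] For each prime $p\nmid mN^*$ there are $u,u',u''\in\cO_0$ with residue $1$ such that, for all $n$,
$$
c_m(p^2n)+u\chi(p)\leg np c_m(n)+u'c_m(n/p^2)\equiv u''a_pc_m(n)\mod 2^B\cO_0\otimes\Lambda(V_m).
$$
Here $\chi(p)\in\Lambda(V_m)$ is the function $a\mapsto\chi_a(p)$, and $2^\infty=0$.
\end{enumerate}
\end{defn}

Let $\cQ$ be the lattice of integral binary quadratic forms $Q=[Q_0,Q_1,Q_2]$ with $N\mid Q_0$. Let $\cQ_\Delta$ be the set of $\Gamma_0(N)$-classes of discriminant $\Delta$, taking only positive definite forms when $\Delta<0$, and $\cQ_{\Delta,r}$ the subset where $Q_1\equiv r\bmod2N$. For positive non-square $\Delta$, let $I(Q)$ be the integral of $f(z)Q(z,1)^{k-1}dz$ over the oriented closed geodesic of $Q$ on $X_0(N)$. These numbers lie in a finitely generated group of periods. After multiplying them all by a power of $2$, we may suppose that they lie in $\cO_0$.

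We use two classical results. The first is Shintani's theta lift \cite[\S\S1--2]{Shintani}; see also \cite{AS} for arbitrary lattice cosets. Let $\phi$ be a $\Gamma_0(N)$-invariant function on $\cQ$, vanishing on square discriminants and periodic modulo a power of $mN^*$. Suppose that $\phi(tQ)=\eta(t)\phi(Q)$ for $t$ prime to $mN^*$, where $\eta$ is a Dirichlet character. Then
\begin{equation}\label{shintani}
\sum_{\Delta>0}s(\Delta)e(\Delta z),\qquad s(\Delta)=\sum_{Q\in\cQ_\Delta}\phi(Q)I(Q),
\end{equation}
is a modular form of weight $k+\frac12$ and level dividing a power of $mN^*$. Its character is $\eta$ times a quadratic or trivial character independent of $\phi$.

If an odd prime $q$ exactly divides the discriminant of $Q$, let $\chi_q(Q)$ be the Legendre symbol of any non-zero value of $Q$ modulo $q$, and put $\chi_a(Q)=\prod_{q\mid a}\chi_q(Q)$. The second result is Waldspurger's formula for genus characters. Let $a,b$ be coprime elements of one class for $2N$, with $\Delta=ab>1$, and let $r^2\equiv\Delta\bmod4N$. Then
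\begin{equation}\label{wald}
|I_r(a,b)|^2=\kappa\,\Delta^{k-1/2}L_a(k)L_b(k),\qquad I_r(a,b)=\sum_{Q\in\cQ_{\Delta,r}}\chi_a(Q)I(Q),
\end{equation}
where $\kappa\neq0$ depends only on $f$ and the class. See \cite[Theorem 6.3.1]{Popa} for this classical form, and \cite[Theorem 4.1]{MW} or \cite[Theorem 1.8]{CST} for the formula at arbitrary level.

\begin{prop}\label{even}
Let $\cD=\cD'$ be a class for $2N$ of sign $+1$. There is a system of precision $\infty$ for $w=w'+w_0$, with a suitable constant $w_0$.
\end{prop}

\begin{proof}
Choose a character $\xi$ modulo $2N$ of $2$-power order whose $p$-component, for each $p^e\,\|\,N$, takes the value $\epsilon_p\chi_a(p^e)$ at $-1$. These values do not depend on $a\in\cD'$. For $a\in V_m$, put $\phi(Q)=\chi_a(Q)\xi(Q_1)$ if $Q$ has discriminant $mn$ with $n$ as in (S1), and $\phi(Q)=0$ otherwise. Then $\eta=\chi_a\xi$. Define $c_m(n)(a)=s(mn)$. Since $a\mapsto\chi_a(Q)$ is a character, $c_m(n)$ lies in $\cO_0\otimes\Lambda(V_m)$. Property (S1) is clear, and (S3) follows on applying the operator $U_m$ to \eqref{shintani}; see \cite[Proposition 1.5]{Shimura}.

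Let $p\nmid2mN$. The Hecke correspondence $T_p$ takes the cycle of $Q$ to the cycles of the restrictions of $Q$ to the $p+1$ sublattices of index $p$. On these forms $\phi$ takes the value $\xi(p)\phi(Q)$. A form of discriminant $p^2\Delta$ arises from $1$, $1+\leg\Delta p$ or $p+1$ superlattices, according as it is not divisible by $p$, exactly divisible by $p$, or divisible by $p^2$. As $I(pQ)=p^{k-1}I(Q)$, this gives the usual relation
\begin{equation}\label{hecke}
\xi(p)a_ps(\Delta)=s(p^2\Delta)+\eta(p)\leg\Delta p p^{k-1}s(\Delta)+\eta(p)^2p^{2k-1}s(\Delta/p^2),
\end{equation}
and hence (S4).

The Atkin--Lehner involution at $p^e\,\|\,N$ changes the sign of $r$ at $p$ only \cite[\S I.1]{GKZ}. It multiplies $\chi_a(Q)$ by $\chi_a(p^e)$, and $I(Q)$ by $\epsilon_p$. So $\xi(r)I_r(a,b)$ is independent of $r$, and $s(ab)=2^{\omega(N)}\xi(r)I_r(a,b)$. Since $f$ has real coefficients, the involution $[Q_0,Q_1,Q_2]\mapsto[-Q_0,Q_1,-Q_2]$ shows that $I_r(a,b)$ is real or purely imaginary. Now \eqref{wald} gives (S2).
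\end{proof}

\section{Hecke algebras modulo 2}

Fix a system, an integer $m$, and an affine subspace $W\subset V_m$ with coordinate functions $x_i$ as in Section 2. Let $j\geq1$, let $\pi$ be a $(j+1)$-st root of a uniformiser of $\cO_0$, and put
$$
\cO=\cO_0[\pi],\qquad y_i=x_i/\pi,\qquad R=\cO[y_1,y_2,\ldots].
$$
Thus $R$ is a local ring of $\cO$-valued functions on $W$, with basis the monomials $y_I$. The quotient $R/\pi^{j+1}$ is an $\BF$-algebra, and $R/\pi=\BF[y_1,y_2,\ldots]/(y_i^2)$. Note that $\chi(p)\equiv1\bmod\pi R$.

Let $g$ be the restriction of $g_m$ to $W$. We also allow $g$ to be the part of this series where $n$ has prescribed Legendre symbols at the primes dividing $m$. That part is a linear combination of quadratic twists, so (S3) and (S4) still hold. Let $\pi^\mu$ be the largest power of $\pi$ dividing all coefficients of $g$ in $R$. We assume that $g\neq0$ and $\ord_2(\pi^\mu)\leq B-1$, and put
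$$
h=\pi^{-\mu}g\ \bmod\ \pi^{j+1}.
$$
By (S4), some coefficient of $h$ with square-free index is non-zero modulo $\pi$.

Let $\theta=\sum_{n\in\BZ}e(n^2z)\equiv1\bmod2$. Consider all series over $R$ whose value at each $a\in W$ is a modular form of weight $k+1$, with the level and character of $g(a)\theta$. They form a finite free $\cO$-module containing a lift $\pi^{-\mu}g\theta$ of $h$. The operators $T_p$, for $p\nmid mN^*$, generate a reduced $R$-algebra $\BT$ of endomorphisms of this module. Let $A$ be the quotient of $\BT$ by the annihilator of $h$.

Modulo $\pi^{j+1}$, the operator $T_p$ acts on coefficients by $c(n)\mapsto c(pn)+\chi(p)c(n/p)$. Its square is therefore the left side of (S4), so $T_p^2$ equals the residue of $a_p$ in $A$. In particular $A$ is local with residue field $\BF$, and we replace $\BT$ by the corresponding local factor.

The Galois representations of the eigenforms combine to give $\rho:\Gamma\to GL_2(\BT\otimes_\cO\overline\BQ_2)$, unramified outside $mN^*$. Its trace $t$ has values in $\BT$, and $t(\Frob_p)=T_p$. In $A$ we have $\det\rho(\Frob_p)=\chi(p)$, and, by the Chebotarev theorem,
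\begin{equation}\label{square}
t(\sigma)^2=\tr\bar\rho(\sigma)\in\BF\qquad(\sigma\in\Gamma).
\end{equation}
It follows that $\rho(\ker\bar\rho)$ is a pro-$2$ group. For square-free $n$ prime to $mN^*$, the $n$-th coefficient of $h$ is the first coefficient of $T_nh$, where $T_n=\prod_{p\mid n}T_p$.

\begin{lem}\label{replace}
Given a system, let $b_0\in\cD$ satisfy $w(b_0)=w_0$, and let $u$ be a product of distinct primes of $S$. There is an $n$ with $nu\in\cD$ and $w(nu)=w_0$. We may require that $n$ have $\omega(b_0)+\omega(u)+2$ prime factors, all as large as we please, and at most $\omega(b_0)$ of them outside $S$. We may also prescribe its Legendre symbols at finitely many primes not dividing $N^*$.
\end{lem}

\begin{proof}
Choose $a>1$ in $\cD'$, prime to $b_0u$ and to the prescribed primes. If $B=\infty$, take $w'(a)<\infty$. If $B<\infty$, take $w'(a)=0$, which is possible by the case $B=\infty$ applied to Proposition \ref{even}. Use the construction above with $m=a$, $W=\{a\}$ and $g=g_m(a)$. By (S2) and (S4), $\ord_2(\pi^\mu)=w'(a)+w_0$, and the $b_0$-th coefficient of $h$ is a unit.

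The function $t:\Gamma\to A$ factors through a finite Galois extension, unramified outside $mN^*$, which we take to contain $F_0(\zeta_{8N^*})$. Replace each prime factor of $b_0$, and each prime factor of $u$, by a new large prime with the same Frobenius class in this extension. Let $n$ be the product of these primes and of two more large primes $p,p'\in S$ with a common Frobenius class. The extension is unramified at the prescribed primes, so the Legendre symbols of $p'$ there can be chosen freely. Now $nu\in\cD$, and $T_{nu}=T_{b_0}T_u^2T_p^2\in\BF^\times T_{b_0}$. Hence the $nu$-th coefficient of $h$ is a unit, and (S2) gives the result.
\end{proof}

Call $\varphi\in\Gamma$ \emph{regular} if $\tr\bar\rho(\varphi)\neq0$. Let $\tau$ be the prime-to-$2$ part of such an element. In a suitable basis, $\rho(\tau)=\mathrm{diag}(\zeta,\zeta^{-1})$, where $\zeta\neq1$ is a root of unity of odd order in $\cO_0$. In this basis $\rho(\varphi)$ is diagonal. Write
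$$
\rho(\sigma)=\mat{\ma(\sigma)}{\mb(\sigma)}{\mc(\sigma)}{\md(\sigma)}.
$$
Then $\ma(\sigma),\md(\sigma)$ are $\cO_0$-linear combinations of $t(\sigma),t(\tau\sigma)$, and $\mb(\sigma)\mc(\sigma')=\ma(\sigma\sigma')-\ma(\sigma)\ma(\sigma')$. So the $\BT$-algebra of Laurent polynomials generated by all $\mb(\sigma)X$ and $\mc(\sigma)X^{-1}$ has $\BT$ as its part of degree zero. Tensoring with $A$, we get a graded commutative ring $A'$ whose part of degree zero is $A$, and a continuous representation
$$
\rho_\varphi:\Gamma\to GL_2(A')
$$
with finite image and trace $t$. Its entries $\ma,\mb,\mc,\md$ have degrees $0,1,-1,0$. By \eqref{square}, the squares of $\ma(\sigma)$, $\md(\sigma)$ and $\mb(\sigma)\mc(\sigma')$ lie in $\BF$.

Let $q\in S$ divide $m$. Choose an element $\gamma_q$ of inertia at $q$ which generates its maximal pro-$2$ quotient. A Frobenius lift at $q$ is regular. Let $\tau_q$ be its prime-to-$2$ part, and let $e_q\in\cO_0+\cO_0\tau_q$ be the element of $\cO_0[\Gamma]$ acting as the projection onto one eigenline of $\tau_q$.

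\begin{lem}\label{inertia}
Put $x=1+\det\rho(\gamma_q)\in\pi A$. In each representation $\rho_\varphi$, the element $\gamma_q$ acts as $z(1+xe_q)$, with $z\in A$ and $z^2=1$. Consequently, for all $\varphi,\sigma\in\Gamma$, we have in $A$
\begin{equation}\label{comm}
t(\varphi\gamma_q\sigma\gamma_q\sigma^{-1})=t(\varphi)+x\,t\big(\varphi(e_q+\sigma e_q\sigma^{-1})\big).
\end{equation}
\end{lem}

\begin{proof}
Inertia at $q$ acts through its quotient $\BZ_2$, on which $\tau_q$ acts trivially because $\BZ_2^\times$ is pro-$2$. So $\gamma_q$ acts through $\rho$ as $z(1-e_q)+z'e_q$, where $z=t(\gamma_q(1-e_q))$ and $zz'=\det\rho(\gamma_q)$. Since $\bar\rho(\gamma_q)=1$, equation \eqref{square} gives $z^2=t(1-e_q)^2=1$ in $A$. This proves the first assertion. The second follows because $x^2=0$.
\end{proof}

Let $\Gamma'$ be the common kernel of the quadratic characters unramified outside $mN^*\infty$. Let $\fA\subset A/\pi$ be the $\BF$-algebra spanned by the products $t(\sigma_1)\cdots t(\sigma_s)$ with $s\geq0$ and $\sigma_1\cdots\sigma_s\in\Gamma'$. For regular $\varphi$ put
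$$
\beta_q(\varphi,\sigma)=t\big(\varphi(e_q+\sigma e_q\sigma^{-1})\big)/t(\varphi)\ \bmod\pi .
$$

\begin{lem}\label{generate}
The dimension of $\fA$ is bounded in terms of $\bar\rho$ and the number of primes outside $S$ which divide $mN^*$. For each regular $\varphi$ and each $q\in S$ dividing $m$, the elements $\beta_q(\varphi,\sigma)$, $\sigma\in\Gamma$, generate $\fA$ as an $\BF$-algebra.
\end{lem}

\begin{proof}
We work with $\rho_\varphi$ modulo $\pi$, which has determinant $1$, and identify elements of $\Gamma$ with their matrices. Let $\fE\subset A'/\pi$ be the $\BF$-algebra generated by all products of two entries of a single matrix $\sigma$, and let $\fE_0$ be its part of degree zero.

Since $\ma\md+\mb\mc=1$ in the local ring $A/\pi$, either $\ma^2\in\BF^\times$ or $\mb^2\mc^2\in\BF^\times$. So each $\sigma$ has an entry $u_\sigma$ with $u_\sigma^2\in\fE^\times$, and then $\sigma\in u_\sigma GL_2(\fE)$. The map $\sigma\mapsto u_\sigma$ is a homomorphism to $(A'/\pi)^\times/\fE^\times$ whose image is killed by $2$, so it is trivial on $\Gamma'$. As $t(\sigma)\in u_\sigma\fE$, we obtain $\fA\subset\fE_0$.

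By Lemma \ref{inertia}, the image of $\Gamma$ modulo scalars is unramified at all primes of $S$. The image of $\Gal(\overline\BQ/F_0)$ is a $2$-group, so Kummer theory over $F_0$ bounds its number of generators modulo scalars. Hence the whole image is generated by scalars and $r$ matrices, with $r$ bounded as in the statement. The scalars have square $1$. So $\fE_0$ lies in the algebra generated by the $r^2+2r$ elements $\ma_i,\md_i,\mb_i\mc_{i'}$ formed from these matrices. Each has its square in $\BF$, whence $\dim\fA\leq2^{r^2+2r}$.

The elements $\beta_q(\varphi,\sigma)$ lie in $\fA$, because $\tau_q\in\Gamma'$ and $t(\varphi)^{-1}\in\BF\,t(\varphi)$. Let $\fB$ be their $\BF$-span. Let $\fL$ be the $\BF$-span of the trace zero matrices $e_q+\sigma e_q\sigma^{-1}$. Since $\varphi$ is diagonal, $\fB$ is the set of diagonal entries of elements of $\fL$. Both $\fL$ and $\BF e_q+\fL$ are stable under conjugation by $\Gamma$. Conjugation by $\tau$ has the distinct eigenvalues $\zeta^2,1,\zeta^{-2}$, so each space is the sum of its upper, diagonal and lower parts.

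Write $E_{11},E_{12},E_{21},E_{22}$ for the matrix units. The diagonal part of $e_q$ has trace $1$, so it is $E_{22}$ plus a scalar. Hence $\fL$ contains
$$
E_{22}+\sigma E_{22}\sigma^{-1}=\mat{\mb\mc}{\ma\mb}{\mc\md}{\mb\mc}
$$
for every $\sigma$. Let $\fL_+$ and $\fL_-$ be the sets of upper right and lower left entries of $\fL$. Inverting $\sigma$ exchanges $\ma$ and $\md$. So the generators $\ma\mb,\mb\md$ of $\fE$ of degree $1$ lie in $\fL_+$, and the generators $\ma\mc,\mc\md$ of degree $-1$ lie in $\fL_-$. Moreover
$$
\sigma E_{12}\sigma^{-1}=\mat{\ma\mc}{\ma^2}{\mc^2}{\ma\mc},\qquad
\sigma E_{21}\sigma^{-1}=\mat{\mb\md}{\mb^2}{\md^2}{\mb\md}.
$$
Therefore $\mc^2\fL_+\subset\fL_-$ and $\mb^2\fL_-\subset\fL_+$, and an element of $\fL_\pm$ times a generator of degree $\mp1$ lies in $\fB$.

Now take a monomial of degree zero in the generators of $\fE$. The generators of degree zero lie in $\BF+\fB$, and each product $\mb(\sigma)^2\mc(\sigma')^2$ lies in $\BF$. After removing these, we can group each remaining generator of degree $\pm2$ with two of degree $\mp1$, and pair off the rest. Every group has its product in $\fB$. So $\fE_0$, and with it $\fA$, lies in the algebra generated by $\fB$.
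\end{proof}

\section{Cubes of twists and the proof of non-vanishing results}

Fix a system. By a \emph{pair} we mean two distinct primes $p,p'\in S$ with $p\equiv p'\bmod8N^*$. A \emph{cube} is given by disjoint pairs $(p_i,p_i')$, $1\leq i\leq d$, and a product $b_*$ of distinct further primes of $S$. For $v\in V=\BF_2^d$ put
$$
b(v)=b_*\prod_{v_i=0}p_i\prod_{v_i=1}p_i',\qquad \bar b(v)=\prod_{v_i=0}p_i'\prod_{v_i=1}p_i .
$$
All the $b(v)$ lie in one class, and we consider cubes for which this class is $\cD$.

Let $j$ be the bound of Lemma \ref{generate} for at most $\omega(2N)+1+\omega(a_{\min})$ primes outside $S$. Let $e$ be the ramification index of the corresponding ring $\cO$ over $\BZ_2$, and fix an integer $K\geq ew_0+j$. Thus $K$ can be chosen to depend only on $f$ and an upper bound for $w_0$. In particular, it does not depend on $\ell$ or $B$.

\begin{prop}\label{cosets}
Assume that $B>K$, and let $C\geq0$ and $\alpha>0$. There is an integer $d_1$ such that, for any $d_1$ disjoint pairs and any $\varepsilon>0$, one can find a finite set $\Sigma$ of primes with $\sum_{p\in\Sigma}1/p<\varepsilon$, and a finite Galois extension $F_1\supset F_0(\zeta_{8N^*})$ of $\BQ$, with the following property.

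Take a cube in $\cD$ which begins with the given pairs and involves no prime of $\Sigma$. Suppose that there is a subset $\Xi\subset\Gal(F_1/\BQ)$ of density at least $\alpha$ such that any two elements of $\Xi$ agreeing on $\zeta_{8N^*}$, equal or not, represent the Frobenius classes of one of the remaining pairs. Then every affine subspace of $V$ of codimension at most $C$ contains a point $v$ with $w(b(v))\leq K$.
\end{prop}

\begin{proof}
Put $r=2^{|\BF|^j}\big(K+j(\lfloor2^C/\alpha\rfloor+1)\big)$ and $d_1=2r+2^C$. Write $V=V_1\oplus V_2$, where $V_1$ corresponds to the first $d_1$ pairs, and let $v_0+H$ be the affine subspace.

\smallskip
\emph{Step 1: the family of modular forms.} By the pigeonhole principle, $H\cap V_1$ contains vectors $\psi_1,\ldots,\psi_r$ with disjoint supports of size two. For $u$ in their span, let $m_0(u)$ and $m_1(u)$ be the parts of $b(v_0+u)$ and $\bar b(v_0+u)$ coming from the first $d_1$ pairs. For $v\in V_2$ we can write
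$$
b(v_0+u+v)=m_0(u)\,n(v).
$$
Apply Lemma \ref{replace} to the system of Proposition \ref{even}. It gives a product $a^\circ$ of large primes, at most $\omega(a_{\min})$ of them outside $S$, with $a^\circ m_1(0)\in\cD'$ and $w'(a^\circ m_1(0))=0$. We fix one $a^\circ$ for each of the $2^{d_1}$ possible values of $m_1(0)$, and let $\Sigma$ be the set of all their prime factors. Its size is bounded, so we can arrange that $\sum_{p\in\Sigma}1/p<\varepsilon$.

Put $m=a^\circ m_0(0)m_1(0)$ and $W=\{a^\circ m_1(u)\}\subset V_m$, with coordinates dual to the $\psi_i$. Let $g$ be the part of $g_m|_W$ where $n$ has the same Legendre symbols as $n(0)$ at the primes dividing $m$. By Lemma \ref{replace} and (S2), some coefficient of $g$ has valuation $w_0$ at $u=0$. Thus Section 4 applies, with $\mu\leq ew_0$.

Once the first $d_1$ pairs are given, only finitely many series $g$ can arise. Let $F_1\supset F_0(\zeta_{8N^*})$ be an extension through which all the corresponding functions $t:\Gamma\to A$ factor.

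\smallskip
\emph{Step 2: a linear functional.} Define the $R$-linear map $\vartheta:A\to R/\pi^{j+1}$ by letting $\vartheta(T)$ be the first coefficient of $TT_{n(0)}h$. By \eqref{square}, there is a homomorphism $U$ from $V_2$ to the units of $A$ with residue $1$, sending the basis vector of a pair $(p,p')$ to a scalar multiple of $T_pT_{p'}$. The $n(v)$-th coefficient of $h$ is $\vartheta(U(v))$, up to a factor in $\BF^\times$.

It is enough to prove that $\vartheta(U(v))\neq0$ for some $v\in H\cap V_2$. Indeed, then $c_m(n(v))|_W=\sum c_Ix_I$ does not lie in $\pi^{\mu+j+1}R$. So $e\ord_2(c_I)+|I|\leq\mu+j$ for some $I$, and $\ord_2(2^{|I|}c_I)\leq K$. Hence some value of $c_m(n(v))$ on $W$ has valuation at most $K$. Since $w'\geq0$, (S2) gives $w(b(v_0+u+v))\leq K$ for some $u\in H$.

We note two properties of $\bar\vartheta=\vartheta\bmod\pi$. First, it is non-zero on $\fA$. To see this, take a square-free $n$ at which the coefficient of $h$ is non-zero modulo $\pi$. By (S1) and the choice of $g$, the integer $n\cdot n(0)$ is a square at all primes dividing $mN^*$. So $T_nT_{n(0)}$ reduces to an element of $\fA$, on which $\bar\vartheta$ does not vanish.

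Secondly, the values of $\bar\vartheta$ on $\fA$ are $\BF$-linear combinations of coefficients of $h$ modulo $\pi$. These have degree at most $\mu$ in the $y_i$, because $x_I=\pi^{|I|}y_I$.

\smallskip
\emph{Step 3: units from inertia.} Let $\Gamma_1$ be the open normal subgroup of those $\gamma\in\Gamma$ with $t(\sigma\gamma)\equiv t(\sigma)\bmod\pi$ for all $\sigma$. View $\Xi$ as a subset of $\Gamma$; its elements are regular. Choose $\varphi_0\in\Xi$ such that $\Xi$ has density at least $\alpha$ in $\varphi_0\Gamma_1$. For $i\leq r$ let $q_i$ be one of the primes moved by $\psi_i$. For this prime, the element $x$ of Lemma \ref{inertia} is $x_i=\pi y_i$.

By Lemma \ref{generate}, $\dim\fA\leq j$, and each of the sets $\{\beta_{q_i}(\varphi_0,\sigma):\sigma\in\Gamma\}$ generates $\fA$. One set $\mathcal B$ occurs for at least $r2^{-|\BF|^j}$ indices $i$. Products of at most $j$ elements of $\mathcal B$ span $\fA$. So there are $\beta_1,\ldots,\beta_s\in\mathcal B$, with $0\leq s\leq j$, and a monomial $y_I$, with $|I|\leq\mu\leq K$, which occurs in $\bar\vartheta(\beta_1\cdots\beta_s)$. Among the indices giving $\mathcal B$, choose disjoint sets $I_1,\ldots,I_s$, disjoint from $I$, each of size greater than $2^C/\alpha$.

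Fix $\nu\leq s$. For $i\in I_\nu$ choose $\sigma_i$ with $\beta_{q_i}(\varphi_0,\sigma_i)=\beta_\nu$, and put $\gamma_i'=\gamma_{q_i}\sigma_i\gamma_{q_i}\sigma_i^{-1}$. This element fixes $\zeta_{8N^*}$. By \eqref{comm} it lies in $\Gamma_1$, and
$$
t(\varphi\gamma_i')\equiv t(\varphi)(1+\pi y_i\beta_\nu)\mod\pi^2A\qquad(\varphi\in\varphi_0\Gamma_1).
$$
By averaging, there is a $\varphi\in\varphi_0\Gamma_1$ such that $\varphi\gamma_i'\in\Xi$ for more than $2^C$ indices $i\in I_\nu$. Fix one such index $i_0$. For each such $i$, some basis vector of $V_2$ comes from a pair with Frobenius classes $\varphi\gamma_{i_0}'$ and $\varphi\gamma_i'$. For two distinct indices $i_\nu,i_\nu'$, these vectors are congruent modulo $H$. Their sum $v_\nu\in H\cap V_2$ satisfies
$$
U(v_\nu)\equiv1+\pi(y_{i_\nu}+y_{i_\nu'})\beta_\nu\mod\pi^2A .
$$
It follows that
$$
\vartheta\Big(\prod_{\nu=1}^s(U(v_\nu)-1)\Big)\equiv\pi^s\prod_{\nu=1}^s(y_{i_\nu}+y_{i_\nu'})\cdot\bar\vartheta(\beta_1\cdots\beta_s)\mod\pi^{s+1}.
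$$
The right side is non-zero, since $s\leq j$ and the monomial $y_I\prod y_{i_\nu}$ occurs in it. The left side is a sum of terms $\vartheta(U(v))$ with $v\in H\cap V_2$, so one of these is non-zero.
\end{proof}

Let $P\subset S$ have natural density $\alpha_P>0$. Let $\cN$ be the set of products of distinct primes of $P$, and $\cN(X)$ the number of them up to $X$. Wirsing's theorem \cite{Wirsing} gives
\begin{equation}\label{wirsing}
\cN(X)\sim c(\alpha_P)\frac X{\log X}\prod_{p\in P,\ p\leq X}\Big(1+\frac1p\Big),\qquad c(\alpha_P)>0 .
\end{equation}
Thus $\cN(tX)\sim t\cN(X)$ for fixed $t>0$. We may also apply \eqref{wirsing} after deleting finitely many primes from $P$. This shows that, for $n\in\cN$, any finitely many of the events $p\mid n$ with $p\in P$ are asymptotically independent, with probabilities $1/(p+1)$.

\begin{lem}\label{pairs}
Let $F_1/\BQ$ be finite Galois. There is a subset $\Xi\subset\Gal(F_1/\BQ)$ of density at least $\alpha_P/3$ with the following property. For any $\sigma,\sigma'\in\Xi$ there are distinct primes $p_1,p_1',p_2,p_2',\ldots$ in $P$, with $p_\nu,p_\nu'$ in the Frobenius classes of $\sigma,\sigma'$, such that $p_\nu/p_\nu'\to1$ and $\sum1/p_\nu=\infty$.
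\end{lem}

\begin{proof}
Cut $[1,\infty)$ into consecutive intervals, the ratio of whose endpoints tends to $1$. Let it do so slowly enough that the number of primes in the intervals tends to infinity, and that $P$ and each Frobenius class have asymptotically their expected share of these primes. For each interval, take the union of the conjugacy classes in which at least a proportion $\alpha_P/2$ of its primes lie in $P$. This union eventually has density at least $\alpha_P/3$. Some union $\Xi$ occurs for a collection of intervals over whose primes $\sum1/p$ diverges. Now match primes within each of these intervals.
\end{proof}

\begin{thm}\label{tight}
For each $\delta>0$ there is an integer $K_1$, depending only on $\delta$, $f$ and an upper bound for $w_0$, as follows. If $w$ has a system of precision $B\geq K_1$, then $\{b\in\cN\cap\cD:w(b)\geq K_1\}$ has upper density at most $5\delta$ in $\cN$.
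\end{thm}

\begin{proof}
Take $C$ and $K_1>K$ from Theorem \ref{zeros}, applied to $\delta$ and $K+1$. Take $d_1$ from Proposition \ref{cosets}, applied to $C$ and $\alpha=\alpha_P/3$.

We claim that, in any cube satisfying the hypotheses of that proposition, the set $Z=\{v:w(b(v))\geq K_1\}$ has density less than $\delta$. Otherwise Theorem \ref{zeros} attaches to $Z$ an affine subspace of codimension at most $C$, and this contains a point $v_1$ with $w(b(v_1))\leq K$. By Lemma \ref{replace}, choose $a^\circ$, prime to all the primes of the cube, with $a^\circ\bar b(v_1)\in\cD'$ and $w'(a^\circ\bar b(v_1))=0$. Put $m=a^\circ\prod p_ip_i'$ and
$$
\Phi(v)=c_m(b_*)\big(a^\circ\bar b(v)\big).
$$
Then $\Phi\in\cO_0\otimes\Lambda(V)$. By (S2), it has valuation at least $K_1$ on $Z$, and at most $K$ at $v_1$. Taking its coordinates in a $\BZ_2$-basis of $\cO_0$, we contradict Theorem \ref{zeros}. This proves the claim.

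It remains to partition most of $\cN$ into such cubes. A \emph{block} is a finite ordered list of disjoint pairs in $P$. Given $n\in\cN$, the \emph{active pair} of a block is its first pair exactly one of whose primes divides $n$, if there is one. We shall choose disjoint blocks so that, for the $i$-th block,
\begin{itemize}
\item every pair satisfies $|\log(p/p')|\leq2^{-i}$;
\item the $n\in\cN$ having no active pair have density at most $2^{-i}\delta$.
\end{itemize}
By the independence noted after \eqref{wirsing}, such a block can be taken arbitrarily far along any sequence from Lemma \ref{pairs}, provided that $\sigma$ and $\sigma'$ agree on $\zeta_{8N^*}$.

First choose $d_1$ blocks, using the field $\BQ(\zeta_{8N^*})$ and $\sigma=\sigma'$. Apply Proposition \ref{cosets} to each of the finitely many selections of one pair from each of these blocks. Let $\Sigma$ be the union of the resulting sets, and $F_1$ the compositum of the resulting fields; the proof of the proposition allows $F_1$ to be enlarged. We may assume that $\sum_{p\in\Sigma}1/p<\delta$, and that $\Sigma$ does not meet these blocks. Next take $\Xi$ from Lemma \ref{pairs} for $F_1$. Choose one further block, avoiding $\Sigma$, for every two elements of $\Xi$ which agree on $\zeta_{8N^*}$.

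Call $n\in\cN$ \emph{good} if it has no prime factor in $\Sigma$ and has an active pair in every block. The other $n$ have upper density at most $2\delta$. Exchanging the two primes of an active pair changes none of the active pairs. So the good elements of $\cD$ are partitioned into cubes, and the claim applies to each of them. A cube which meets $[1,X]$ lies in $[1,3X]$. The number of $b\leq X$ in our set is therefore at most $(2\delta+o(1))\cN(X)+\delta\cN(3X)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0}]
Apply Theorem \ref{tight} to the system of Proposition \ref{even}, for each of the finitely many classes for $2N$ of sign $+1$. On such a class, $2w(n)$ and $\ord_2L_n(k)$ differ by a constant.
\end{proof}

\section{Heegner points and twists of root number $-1$}

In this section $k=1$. Let $\cO_f$ be the ring of integers of the coefficient field $K_f$ of $f$, let $\fp$ be its prime determined by $\ord_2$, and let $\cO_\fp\subset\cO_0$ be the completion. Choose the abelian variety $A_f$ in its isogeny class so that $\cO_f$ acts on it. Let $\wp:X_0(N)\to A_f$ be a modular parametrisation with $\wp(\infty)=0$. For a field $K'$ write $A_f(K')_\fp=A_f(K')\otimes_{\cO_f}\cO_\fp$.

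If $K'$ is multiquadratic, then $A_f(K')_\fp$ is torsion-free. Indeed, the prime-to-$2$ part of a regular element of $\Gamma$ fixes $K'$, but fixes no non-zero point of $A_f[\fp]$.

Fix a class $\cD_0$ for $2N$ of sign $-1$. Let $\cD_0'$ be the class such that $-ab$ is a square at every $p\mid2N$ for $a\in\cD_0'$, $b\in\cD_0$. It has sign $+1$ by \eqref{sign}. Let $\xi$ be the character attached to $\cD_0'$ in the proof of Proposition \ref{even}. Write $\BQ_{(n)}$ for the field cut out by $\chi_n$. For coprime $a\in\cD_0'$ and $b\in\cD_0$, and $r^2\equiv-ab\bmod4N$, put
$$
Y_r(a,b)=\sum_{Q\in\cQ_{-ab,r}}\chi_a(Q)\,\wp(z_Q)\in A_f(\BQ_{(a)}\BQ_{(b)})_\fp ,
$$
where $z_Q$ is the root of $Q(z,1)$ in the upper half plane. An Atkin--Lehner involution multiplies $\wp$ by $\epsilon_p$, up to a rational torsion point. So, as in Proposition \ref{even}, $\xi(r)Y_r(a,b)$ is independent of $r$. In particular $Y(a,b)=Y_r(a,b)$ is well defined up to sign.

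\begin{lem}\label{GZ}
We have $Y(a,b)\neq0$ if and only if $L_a(1)L_b'(1)\neq0$, and $\Gamma$ acts on $Y(a,b)$ through $\chi_b$. If $w'(a)=0$, then for every $a'\in\cD_0'$ prime to $b$ we have $Y(a',b)=cY(a,b)$, with $c\in\cO_\fp$ and $\ord_2c=w'(a')$.
\end{lem}

\begin{proof}
Since $-ab\equiv1\bmod8$, the field $\BQ(\sqrt{-ab})$ has only the units $\pm1$. By the Gross--Zagier formula \cite[Theorem I.6.3]{GZ}, the $f$-component of the point defining $Y(a,b)$ has height $\kappa\sqrt{ab}\,L_a(1)L_b'(1)$, where $\kappa\neq0$ depends only on $\wp$. This gives the first assertion.

Suppose that this height is non-zero. By \cite{GZ,KoL}, the $\chi_a$-part of $A_f(\BQ_{(a)})\otimes\BQ$ is zero, and the $\chi_b$-part of $A_f(\BQ_{(b)})\otimes\BQ$ has dimension one over $K_f$. Our point lies in the sum of these two spaces, and hence in the second. Thus the points for $a$ and $a'$ are proportional by some $c\in K_f$, and comparing heights gives $c^2=\sqrt{a'/a}\,L_{a'}(1)/L_a(1)$. If instead $L_b'(1)=0$, all the points vanish and the last assertion is trivial.
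\end{proof}

\begin{lem}\label{ell}
There are $a^{(1)},a^{(2)}\in\cD_0'$ and $b^{(1)},b^{(2)}\in\cD_0$, pairwise coprime, and a constant $c_0$, with the following property. For every large $B$ there are a prime $\ell\equiv3\bmod4$, outside $S$ and not dividing $N$, a place above $\ell$, and $\cO_\fp$-linear maps $\lambda_i:A_f(\BF_{\ell^2})_\fp\to\cO_\fp/2^B$, such that for $i=1,2$
$$
\chi_{b^{(i)}}(\ell)=(-1)^i=-\chi_{a^{(i)}}(\ell),\qquad \ord_2\lambda_i\big(\overline{Y(a^{(i)},b^{(i)})}\big)\leq c_0 .
$$
Here the bar denotes reduction at the chosen place.
\end{lem}

\begin{proof}
By \cite{FH}, choose the four integers greater than $1$, pairwise coprime, and such that both points $Y_i=Y(a^{(i)},b^{(i)})$ are non-zero. Let $K'$ be the compositum of their quadratic fields, $T$ the $\fp$-adic Tate module of $A_f$, and $\Gamma_\infty$ the subgroup of $\Gamma$ acting trivially on $K'$ and $T$. Since $T$ is unramified outside $2N$, there is a $\sigma\in\Gamma$ which acts on $T$ as complex conjugation, and on $K'$ with the signs required of $\Frob_\ell$.

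Let $\kappa_i:\Gamma_\infty\to T$ be the Kummer homomorphism of $Y_i$. The image of $\Gal(\overline\BQ/K')$ on $T$ contains a non-trivial homothety \cite{Bog}, so its first cohomology with values in $T\otimes\BQ$ vanishes. Therefore $\kappa_i\neq0$. The image of $\kappa_i$ is stable under $\Gamma$, so it spans the irreducible representation $T\otimes\BQ$ \cite{Ribet}. For $\gamma\in\Gamma_\infty$ we have
$$
\kappa_i\big((\sigma\gamma)^2\big)=\kappa_i(\sigma^2)+\big(1+(-1)^i\sigma\big)\kappa_i(\gamma).
$$
This vanishes on at most one coset of a subgroup of infinite index. So we can fix $\gamma$ for which it is non-zero for both $i$, and $c_0$ such that neither value lies in $2^{c_0}T$.

Given $B$, choose $\ell$ and a place above it with Frobenius $\sigma\gamma$ in a finite Galois extension containing $K'$, through which $T/2^B$ and both Kummer cocycles modulo $2^B$ factor. Then $\ell\equiv-1$ and $a_\ell\equiv0$ modulo $2^B\cO_\fp$. The Kummer map $A_f(\BF_{\ell^2})_\fp\to T/2^B$ sends the reduction of $Y_i$ to $\kappa_i((\sigma\gamma)^2)$. Take for $\lambda_i$ a suitable coordinate of this map.
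\end{proof}

Put $N^*=2N\ell$ and fix $i\in\{1,2\}$. Let $\cD'$ and $\cD$ be the classes for $N^*$ of $a^{(i)}$ and $b^{(i)}$. For each $b\in\cD$ use Lemma \ref{replace} to choose $a\in\cD'$, prime to $b$, with $w'(a)=0$, and put
$$
w(b)=\ord_2\Big(2^{1+\omega(N)}\lambda_i\big(\overline{Y(a,b)}\big)\Big),
$$
the zero element of $\cO_\fp/2^B$ having valuation $\infty$. By Lemmas \ref{GZ} and \ref{ell}, $w(b)=\infty$ whenever $L_b'(1)=0$, and $w_0\leq c_0+1+\omega(N)$ for large $B$.

\begin{prop}\label{odd}
For large $B$, the function $w$ has a system of precision $B$.
\end{prop}

\begin{proof}
Let $s=(E_s,C_s)$ run over the supersingular points of $X_0(N)$ in characteristic $\ell$. They are defined over $\BF_{\ell^2}$. Choose a lift $\Psi(s)\in\cO_\fp$ of $\lambda_i(\wp(s))$. Then $T_p\Psi\equiv a_p\Psi\bmod2^B$ for $p\nmid N\ell$. Let $G_s$ be the lattice of trace zero elements of $\BZ+2\,\mathrm{End}(E_s,C_s)$, with the positive definite form $-x^2$, as in \cite{Gross}.

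Suppose that $x\in G_s$ and $x^2=-mn$, with $n$ as in (S1). Then $-mn$ is a square at all $p\mid2N$, and a non-square at $\ell$. We attach three invariants to $x$.
\begin{itemize}
\item The endomorphism $(1+x)/2$ acts on $C_s$ as $(1+r(x))/2$, for a unique odd $r(x)$ modulo $2N$.
\item On the tangent space, $x$ acts as $u(x)\sqrt{-1}$ with $u(x)\in\BF_\ell^\times$, where $\sqrt{-1}\in\BF_{\ell^2}$ is fixed.
\item For $q\mid m$, $x$ is a non-zero nilpotent on $E_s[q]$. Fix an isomorphism $\mu_q\cong\BZ/q$. The Weil pairing gives a quadratic form $y\mapsto\langle y,xy\rangle$ of rank one, and we let $\chi_q(x)$ be the Legendre symbol of its non-zero values.
\end{itemize}
For $a\in V_m$ put $\phi(x)=\xi(r(x))\leg{u(x)}\ell\prod_{q\mid a}\chi_q(x)$, and put $\phi(x)=0$ for all other $x\in G_s$. This function is periodic modulo a power of $mN^*$, and $\phi(tx)=\eta(t)\phi(x)$ with $\eta=\chi_a\xi\chi_\ell$. By \eqref{sign} we have $\chi_a\xi(-1)=-1$, so $\phi$ is even. Define
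$$
c_m(n)(a)=\sum_s\frac{2\Psi(s)}{|\mathrm{Aut}(s)|}\sum_{x\in G_s,\ x^2=-mn}\phi(x).
$$
As $-mn\equiv1\bmod8$, each $(s,x)$ has automorphism group $\pm1$. So this is the sum of $\Psi(s)\phi(x)$ over isomorphism classes of such pairs, and $c_m(n)\in\cO_0\otimes\Lambda(V_m)$.

Property (S1) is clear. The lattices $G_s$ have a common discriminant, so (S3) follows from the transformation law of theta series \cite[Propositions 2.1 and 1.5]{Shimura}. For (S4), an isogeny $\iota:s\to s'$ of degree $p$ takes $x$ to $x'=\iota x\hat\iota$, and $\phi(x')=\xi\chi_\ell(p)\phi(x)$. The number of ways in which a given $(s',x')$ arises is the same local count as in Proposition \ref{even}. So \eqref{hecke} holds modulo $2^B\cO_0\otimes\Lambda(V_m)$, with $\Delta=-mn$ and with $\xi\chi_\ell$ in place of $\xi$.

Finally let $mn=ab$ be square-free. By Deuring's lifting theorem, reduction identifies the Heegner points $z_Q$, $Q\in\cQ_{-ab}$, equipped with the endomorphism $\sqrt{-ab}$, with the classes of pairs $(s,x)$ having one of the two possible values of $u(x)$. The map $x\mapsto-x$ gives the remaining pairs. Under this identification $r(x)\equiv Q_1\bmod 2N$. Also $\chi_q(x)=\pm\chi_q(Q)$, with a sign independent of $Q$, since on the period lattice the Riemann form $\langle y,xy\rangle$ is equivalent to $\pm2Q$. Hence $c_m(n)(a)$ is congruent modulo $2^B$ to a root of unity times $2^{1+\omega(N)}\lambda_i(\overline{Y(a,b)})$. Now (S2) follows from Lemma \ref{GZ}.
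\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $\cD_0$ and $\delta>0$. The bound $w_0\leq c_0+1+\omega(N)$ does not depend on $B$ or $\ell$. So we may first take $K_1$ from Theorem \ref{tight}, and then choose a large $B\geq K_1$ and a prime $\ell$ as in Lemma \ref{ell}. The two classes $\cD$, for $i=1,2$, cover $\cN\cap\cD_0$, because $\ell\notin P$. By Proposition \ref{odd} and Theorem \ref{tight}, the $b\in\cN\cap\cD_0$ with $L_b'(1)=0$ have upper density at most $10\delta$. Since $\delta$ is arbitrary and there are finitely many classes $\cD_0$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmE} and Corollary \ref{corE}]
Let $f$ be the newform of $E$. An odd prime $q$ of good reduction is inert in $F$ exactly when $E(\BF_q)[2]=0$, that is, when $a_q$ is odd. So (1) follows from Theorems \ref{thm0} and \ref{thm1}. The real period of $E^{(M)}$, multiplied by $\sqrt{|M|}$, takes only finitely many values, so (2) follows from Theorem \ref{thm0}. The last assertion is the theorem of Gross--Zagier and Kolyvagin.

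For the corollary, the root numbers of $E^{(M)}$ and $E$ differ by $\prod_{q\mid M}\leg{-N}q$. Inert primes split in $\BQ(\sqrt{\Delta_E})$, which settles the case of equal fields. Otherwise $\sqrt{-N}\notin\BQ(E[2])$, and both values of $\leg{-N}q$ occur on Chebotarev subsets of $P$. As in the proof of Theorem \ref{tight}, take one long list of disjoint pairs of primes of $P$, now with opposite symbols and with ratio close to $1$. Exchanging the active pair reverses the root number, is defined outside a set of arbitrarily small density, and changes $|M|$ by a factor arbitrarily close to $1$. By \eqref{wirsing}, each root number has density $\frac12$.
\end{proof}

\end{document}
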